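# Sharp Hardy–Littlewood–Sobolev inequalities on rank-one spheres beyond positive definiteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the sharp constant and all extremals of the conformally invariant Hardy–Littlewood–Sobolev (HLS) inequality on the quaternionic Heisenberg groups for $0<\lambda<4$, and on the octonionic Heisenberg group for $0<\lambda<12$. These are the ranges left open by Christ, Liu and Zhang. The same proof gives the sharp reversed inequality, for every $\lambda<0$, on these groups and on every Heisenberg group of dimension at least five.

## 1. Introduction

Let $\mathbb F$ be the complex numbers, the quaternions or the octonions, and let $d=\dim_{\mathbb R}\mathbb F$. Let $n\ge1$, with $n=1$ if $d=8$, and put
$$m=dn,\qquad Q=m+2d-2 .$$
Let $S$ be the unit sphere of $\mathbb F^{n+1}=\mathbb R^{m+d}$, with uniform probability measure $\sigma$. For $x\in S$, let $L_x$ be the $\mathbb F$-line through $x$, that is, the real span of its Hopf fibre. Let $P_x$ be the orthogonal projection onto $L_x$, and set
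$$\delta(x,y)=|x-P_xy|\qquad(x\in S,\ |y|\le1).$$
For $d=2,4$ this is $|1-x\cdot\bar y|$. For $d=8$ it is the invariant form of that expression.

For $\lambda<Q$, $\lambda\neq0$, and $f,g\ge0$, define
$$I_\lambda(f,g)=\iint\frac{f(x)g(y)}{\delta(x,y)^{\lambda/2}}\,d\sigma(x)\,d\sigma(y),\qquad p=\frac{2Q}{2Q-\lambda}.$$
The sharp HLS problem is to maximize $I_\lambda(f,g)/(\|f\|_p\|g\|_p)$ when $\lambda>0$. The reversed problem is to minimize it when $\lambda<0$, in which case $0<p<1$.

### Previous results

The Euclidean problem was solved by Lieb [L], and its reversed form by Dou and Zhu [DZ].

For $d=2$, Jerison and Lee [JL] solved the case $\lambda=Q-2$. Branson, Fontana and Morpurgo [BFM] treated the logarithmic endpoint $\lambda\to0$. Frank and Lieb [FL] solved the whole range $0<\lambda<Q$.

For $d=4$, Ivanov, Minchev and Vassilev [IMV] solved the case $\lambda=Q-2$. Christ, Liu and Zhang extended the Frank–Lieb method to $d=4$, $\lambda\ge4$ [CLZ1] and to $d=8$, $\lambda\ge12$ [CLZ2]. For smaller $\lambda>0$ they obtained existence of extremals and local extremality of constants, and left the global problem open. In that range the kernel has negative eigenvalues. The reduction to $f=g$ is then unavailable, and the spectral inequality behind the Frank–Lieb method fails.

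For $\lambda<0$ and $d=2$, Han and Zhang [HZ] proved the reversed inequality and existence of extremals. To my knowledge, the extremals and the value of the constant were not known.

### New results

Put
$$Z_\lambda=\frac{\Gamma\big(\frac{m+d}2\big)\,\Gamma\big(\frac{Q-\lambda}2\big)}{\Gamma\big(\frac{m+d}2-\frac\lambda4\big)\,\Gamma\big(\frac Q2-\frac\lambda4\big)} .$$

**Theorem 1.** *Let $f,g\in L^p(S)$ be nonnegative and nonzero.*

*(a) If $0<\lambda\le Q-2-12/m$, then $I_\lambda(f,g)\le Z_\lambda\|f\|_p\|g\|_p$.*

*(b) If $\lambda<0$ and $m\ge4$, or if $\lambda=-4$ and $m=2$, then $I_\lambda(f,g)\ge Z_\lambda\|f\|_p\|g\|_p$.*

*In both cases, equality holds if and only if $f$ and $g$ are positive multiples of the same function $\delta(\cdot,a)^{-(2Q-\lambda)/2}$, with $|a|<1$.*

The upper bound in (a) is at least $5$ when $d=4$, and equals $37/2$ when $d=8$. So (a) covers both open ranges. Together with [L, FL, CLZ1, CLZ2], it completes the sharp conformally invariant HLS inequality on the boundaries of all noncompact rank-one symmetric spaces, for all $0<\lambda<Q$.

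Part (b) covers every sphere above except the CR sphere $S^3$. There I obtain only $\lambda=-4$.

**Group form.** On $\mathbb F^n\times\operatorname{Im}\mathbb F$, put $|(z,t)|=(|z|^4+|t|^2)^{1/4}$ and $W=(1+|z|^2)^2+|t|^2$. The Cayley transform $\mathcal C$ has Jacobian proportional to $W^{-Q/2}$ and satisfies
$$\delta(\mathcal Cu,\mathcal Cv)=2\,W(u)^{-1/2}W(v)^{-1/2}|v^{-1}u|^2$$
(see [ACD, CLZ1]). Theorem 1 is therefore equivalent to the corresponding inequality for the kernel $|v^{-1}u|^{-\lambda}$. Its sharp constant is $2^{\lambda/2}\big(\int W^{-Q/2}\big)^{\lambda/Q}Z_\lambda$. Its extremal is $W^{-(2Q-\lambda)/4}$, up to multiples, translations and dilations.

The logarithmic endpoint follows as well. It is new for $d=4,8$.

**Corollary 2.** *If $m\ge4$ and $\rho_1,\rho_2$ are probability densities on $(S,\sigma)$ of finite entropy, then*
$$\iint\rho_1(x)\rho_2(y)\log\frac1\delta\;\le\;\iint\log\frac1\delta+\frac1Q\int(\rho_1\log\rho_1+\rho_2\log\rho_2).$$
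*Equality holds when $\rho_1=\rho_2$ is proportional to $\delta(\cdot,a)^{-Q}$, $|a|<1$.*

### Method

We adapt the scheme that Ho [H] uses for the Webster scalar curvature flow on the CR sphere. One normalizes by the noncompact automorphism group, uses a Kazdan–Warner identity to dispose of the modes created by that group, and concludes from a spectral gap. Such normalizations go back to Hersch and to Chang and Yang. Frank and Lieb [FL] combined them with the second variation of the HLS functional.

Here the three steps take the following form.

1. We normalize by minimizing a Fisher information, in place of the usual centre of mass. This one choice centres the test functions for both $f$ and $g$.
2. The role of the Kazdan–Warner identity is played by a second-order intertwining relation.
3. The spectral gap comes from the second variation and is applied to the *square* of the linearized operator. The signs of the eigenvalues then play no role.

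The outcome is a local integral inequality, which only constants can satisfy.

## 2. The kernel

Throughout, we write
$$\alpha=\frac\lambda2,\qquad q=\frac Q\alpha,\qquad \kappa=\frac{\alpha}{Q-\alpha},\qquad \tau=\frac Q2-1-\alpha,\qquad M=\max\Big\{\frac32,\,-\alpha-\frac12\Big\}.$$
Then $1/p+1/q=1$, $\ p-1=\kappa$, $\ q-1=1/\kappa$ and $0<|\kappa|<1$. The hypotheses of Theorem 1 are used only through
$$m\tau\ge4M. \tag{1}$$
In case (a), this is exactly the stated bound on $\lambda$. If $m\ge4$ and $\alpha<0$, it follows from $\tau\ge2-\alpha$. If $m=2$ and $\alpha=-2$, both sides equal $6$. In particular, $\tau>0$.

Let $Kf(x)=\int\delta(x,y)^{-\alpha}f(y)\,d\sigma(y)$.

### Standard geometry

Let $H_x=L_x^\perp$ be the horizontal space, which has dimension $m$. We write $\nabla h$ for the projection of the round gradient onto $H_x$, viewed as a vector of $\mathbb R^{m+d}$. Thus $\langle x,\nabla h\rangle=0$. Put $\Delta=\operatorname{div}\nabla$, and let $\operatorname{Hess}$ be the round Hessian.

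We use the following standard facts. See [GWZ] for (S1) and (S2), and [CDKR, ACD] for (S3).

**(S1)** The Hopf fibration is a Riemannian submersion with totally geodesic fibres, and $H$ is bracket generating. The compact group $G_0$ of orthogonal maps preserving the fibration is transitive on $S$.

By O'Neill's formulas, $\Delta h$ is the trace of $\operatorname{Hess}h$ on $H$, and
$$\langle\nabla h,\nabla|\nabla h|^2\rangle=2\operatorname{Hess}h(\nabla h,\nabla h).$$
In particular, $\Delta x_i=-mx_i$ for the coordinate functions.

**(S2)** Any two lines are isoclinic: $|P_xv|^2=\Phi|v|^2$ for all $v\in L_y$, where $\Phi=\Phi(x,y)=d^{-1}\operatorname{tr}(P_xP_y)$.

Since $\Phi$ is symmetric, polarization gives $P_xP_yx=\Phi x$. Also $\delta^2=1-2\langle x,y\rangle+\Phi$ is symmetric on $S\times S$.

**(S3)** The isometry group $G$ of the hyperbolic space over $\mathbb F$ acts on its boundary $S$. Each $\gamma\in G$ preserves $H$ and multiplies lengths in $H$ by a function $\omega_\gamma$. Its Jacobian is $\omega_\gamma^Q$, and
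$$\delta(\gamma x,\gamma y)=\omega_\gamma(x)\,\omega_\gamma(y)\,\delta(x,y).$$
The functions $\omega_\gamma$ are exactly the functions
$$\omega_a=\frac{\sqrt{1-|a|^2}}{\delta(\cdot,a)},\qquad |a|<1 .$$

For $f^\gamma=\omega_\gamma^{Q-\alpha}\,f\circ\gamma$, it follows that $\|f^\gamma\|_p=\|f\|_p$ and $K(f^\gamma)=\omega_\gamma^\alpha\,(Kf)\circ\gamma$. Hence $\|Kf\|_q$ and $I_\lambda$ are $G$-invariant. We also note that
$$\delta(x,a)\ge1-\langle x,a\rangle,\qquad \delta(x,a)=1-\langle x,a\rangle+O(|a|^2)\ \text{ in }C^1(S)\text{ as }a\to0. \tag{2}$$

### The constant

For fixed $x$, the vector $z=P_xy$ has density proportional to $(1-|z|^2)^{m/2-1}$ on the unit ball of $L_x$. Take polar coordinates centred at $x$, with $r=|x-z|=\delta$ and with $\vartheta$ the angle between $x-z$ and $x$. The density becomes a multiple of
$$r^{Q/2-1}(2\cos\vartheta-r)^{m/2-1}\sin^{d-2}\vartheta\,dr\,d\vartheta,\qquad 0<r<2\cos\vartheta .$$
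Two beta integrals and the duplication formula give $K1=Z_\lambda$.

The same density shows that $\sigma\{\delta(x,\cdot)<r\}\le Cr^{Q/2}$. In particular $\delta^{-\alpha-1}$ is integrable, because $\tau>0$. For $\lambda>0$, the weak Young inequality [FS] gives the boundedness of
$$K:L^r\to L^\ell,\qquad \frac1\ell=\frac1r-1+\frac\lambda Q,\quad 1<r<\ell<\infty. \tag{3}$$

### Differential identities

**Lemma 3.** *Let $\chi=-\log\delta(x,y)$ for distinct $x,y\in S$, and take derivatives in $x$. Then*
$$|\nabla\chi|^2=\frac{1-\Phi}{\delta^2}\le\frac2\delta, \tag{4}$$
$$x|\nabla\chi|^2+\nabla\chi=\frac{x+y-P_xy-P_yx}{\delta^2}, \tag{5}$$
$$\Delta\chi=\frac m2-\Big(\frac Q2-1\Big)|\nabla\chi|^2. \tag{6}$$
*For every unit vector $e\in H_x$, we have $|\operatorname{Hess}\chi(e,e)|\le C/\delta$ and*
$$\operatorname{Hess}\chi(e,e)\ge\frac12-\frac32|\nabla\chi|^2+2\langle\nabla\chi,e\rangle^2. \tag{7}$$

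*Proof.* Put $v=y-P_yx\in L_y$. Then $\delta^2=|v|^2$, and the Euclidean gradient of $|v|^2$ in $x$ is $-2v$. Hence
$$\nabla\chi=\frac{v-P_xv}{\delta^2}=\frac{y-P_yx-P_xy+\Phi x}{\delta^2}.$$
By (S2), $|v-P_xv|^2=(1-\Phi)\delta^2$. Together with $\delta\ge1-\sqrt\Phi$, this proves (4). Identity (5) follows.

Along the great circle $x\cos t+e\sin t$, the function $\delta^2=1-2\langle x,y\rangle+|P_yx|^2$ has second derivative $2|P_ye|^2+1-\Phi-\delta^2$ at $t=0$. Therefore
$$\operatorname{Hess}\chi(e,e)=\frac12-\frac12|\nabla\chi|^2+2\langle\nabla\chi,e\rangle^2-\frac{|P_ye|^2}{\delta^2}.$$
For a unit vector $w\in L_y$, we have $\langle e,w\rangle=\langle e,w-P_xw\rangle\le\sqrt{1-\Phi}$. Thus $|P_ye|^2\le1-\Phi$, which gives (7) and the bound $C/\delta$.

Finally, the sum of $|P_ye|^2$ over an orthonormal basis of $H_x$ is $\operatorname{tr}\big(P_y(1-P_x)\big)=d(1-\Phi)$. This gives (6), since $m/2+d-2=Q/2-1$. ∎

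For $w\in\mathbb R$, define an $\mathbb R^{m+d}$-valued differential operator by
$$D_wh=x\,\Delta h+\Big(w-\frac Q2+1\Big)\nabla h-\frac{wm}2\,x\,h .$$
Its $i$-th component is
$$\operatorname{div}(x_i\nabla h)+\Big(w-\frac Q2\Big)\langle\nabla x_i,\nabla h\rangle-\frac{wm}2x_ih.$$
Since $\Delta x_i=-mx_i$, integration by parts gives
$$\int h_1\,D_wh_2\,d\sigma=\int h_2\,D_{Q-w}h_1\,d\sigma. \tag{8}$$

**Lemma 4.** *The operator $K$ maps $L^\infty$ to $C^1$ and $C^k$ to $C^{k+1}$. For smooth $h$, the horizontal gradient and horizontal Hessian of $Kh$ can be computed under the integral sign, and*
$$D_\alpha Kh=KD_{Q-\alpha}h. \tag{9}$$

*Proof.* Let $\eta$ be smooth, zero near $0$, and equal to $1$ on $[1,\infty)$. Let $K_\varepsilon$ be the operator with smooth kernel $k_\varepsilon=\delta^{-\alpha}\eta(\delta/\varepsilon)$.

Because $\delta$ is Lipschitz, the full gradient of $k_\varepsilon$ is bounded by $C\delta^{-\alpha-1}$, uniformly in $\varepsilon$. By Lemma 3, so is its horizontal Hessian. This bound is integrable, so $K_\varepsilon h\to Kh$ in $C^1$ for bounded $h$.

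The operators $K_\varepsilon$ commute with the Killing fields of $G_0$, which span every tangent space. So the convergence holds in $C^{k+1}$ when $h\in C^k$. Dominated convergence now justifies differentiation under the integral.

By (6), for $x\neq y$,
$$D_\alpha^{(x)}\delta^{-\alpha}=-\alpha\tau\,\delta^{-\alpha}\big(x|\nabla\chi|^2+\nabla\chi\big).$$
By (5), the right side is symmetric in $x$ and $y$. Hence $D_\alpha^{(x)}k_\varepsilon-D_\alpha^{(y)}k_\varepsilon$ vanishes where $\delta>\varepsilon$, and it is bounded by $C\delta^{-\alpha-1}$ elsewhere. Integrate it against $h(y)$, use (8), and let $\varepsilon\to0$. This gives (9). ∎

## 3. Existence and regularity of extremals

Existence is known in most of the cases we need [CLZ1, CLZ2, HZ]. We include a proof covering all of them, using standard arguments of Hersch, Lions, Lieb and Brezis–Kato.

Let $\Lambda$ be the supremum (if $\alpha>0$) or the infimum (if $\alpha<0$) of
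$$R(f)=\|Kf\|_q/\|f\|_p$$
over nonzero $f\ge0$ in $L^p$. By Hölder's inequality, or its reverse form, $\Lambda$ is the best constant in Theorem 1. An *extremal pair* is a pair of nonzero nonnegative functions in $L^p$ with $I_\lambda(f,g)=\Lambda\|f\|_p\|g\|_p$.

**Proposition 5.** *Extremal pairs exist. Every extremal pair is smooth and positive. After multiplying $f$ and $g$ by positive constants, it satisfies*
$$Kg=f^\kappa,\qquad Kf=g^\kappa. \tag{10}$$

*Proof.* If $g=(Kf)^{q-1}$, then $\int fKg=\int gKf=\|g\|_p\|Kf\|_q$. Hölder's inequality and its reverse form therefore give
$$R(g)\ge R(f)\ \text{ if }\alpha>0,\qquad R(g)\le R(f)\ \text{ if }\alpha<0. \tag{11}$$
Moreover, if $R(f)=\Lambda$, then $(f,g)$ is an extremal pair. So for existence it suffices to show that $R$ attains $\Lambda$.

*Existence for $\alpha>0$.* Take bounded $f_k\geq0$ with $\|f_k\|_p=1$ and $R(f_k)\to\Lambda$. By (2), the function $a\mapsto-\int f_k^p\log\omega_a$ tends to $+\infty$ as $|a|\to1$. Choose a minimum point $a$, and replace $f_k$ by $f_k^\gamma$, where $\omega_{\gamma^{-1}}=\omega_a$. By the chain rule for $\omega$, the minimum is now at $a=0$. Differentiating there gives $\int xf_k^p\,d\sigma=0$.

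Pass to a subsequence such that $f_k\rightharpoonup f$ in $L^p$ and $f_k^p\sigma\rightharpoonup\nu$ as measures. The operator $K$ is compact on $L^p$, being the norm limit of the $K_\varepsilon$. So we may also assume that $Kf_k\to Kf$ a.e.

Suppose that $f=0$, so that $\|f_k\|_1\to0$. The measure $\nu$ has barycentre $0$, so it is not a point mass. Choose a spherical cap $A$ with $\nu(\partial A)=0$ and $t=\nu(A)\in(0,1)$. Let $E$ be $A$ or its complement, and let $E_\varepsilon$ be its $\varepsilon$-neighbourhood. Then
$$\|1_EKf_k\|_q\le\Lambda\|1_{E_\varepsilon}f_k\|_p+C_\varepsilon\|f_k\|_1 .$$
Let $k\to\infty$ and then $\varepsilon\to0$. We obtain $1\le t^{q/p}+(1-t)^{q/p}$, which is false because $q>p$. Hence $f\ne0$.

The functions $g_k=(Kf_k/\|Kf_k\|_q)^{q-1}$ have unit $L^p$ norm and converge a.e. to some $g\ne0$. They form a maximizing sequence by (11). Along a subsequence, $Kg_k\to Kg$ a.e. With $t=\|g\|_p^p\in(0,1]$, the Brezis–Lieb lemma [BL] gives
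$$\Lambda^q\le\|Kg\|_q^q+\Lambda^q(1-t)^{q/p}\le\Lambda^q\big(t^{q/p}+(1-t)^{q/p}\big).$$
Thus $t=1$ and $R(g)=\Lambda$.

*Existence for $\alpha<0$.* If $f\notin L^1$, then $Kf$ is finite at no more than one point. So we may take a minimizing sequence $f_k$ in $L^1$. If $\omega_{\gamma^{-1}}=\omega_a$, then
$$\int f_k^\gamma\,d\sigma=(1-|a|^2)^{-|\alpha|/2}\int\delta(x,a)^{|\alpha|}f_k(x)\,d\sigma(x).$$
This tends to $+\infty$ as $|a|\to1$. Minimizing over $\gamma$ and rescaling, we arrange that $\int f_k=1$ and $\int xf_k=0$. By (2),
$$Kf_k(x)\ge\int(1-\langle x,y\rangle)^{|\alpha|}f_k(y)\,d\sigma(y)\ge\tfrac12 .$$
The last step uses Jensen's inequality if $|\alpha|\ge1$, and the bound $t^{|\alpha|}\ge t/2$ on $[0,2]$ otherwise.

The functions $Kf_k$ are also uniformly bounded and equicontinuous. Hence a subsequence of $(Kf_k)^{q-1}$ converges uniformly to a positive function. By (11), this function is a minimizer.

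*Regularity.* For an extremal pair, equality in Hölder's inequality gives (10) up to positive constants. These can be scaled away because $\kappa^2\ne1$.

If $\alpha<0$, then $f,g\in L^1$, so $Kf$ and $Kg$ are continuous and positive.

If $\alpha>0$, put $u=Kg$ and $v=Kf$. These functions lie in $L^q$ and are bounded below by a positive constant. For $N>0$, (10) gives
$$u=K(V_1v)+b_1,\qquad v=K(V_2u)+b_2,$$
where $V_1=v^{q-2}1_{\{v>N\}}$, $V_2=u^{q-2}1_{\{u>N\}}$, and $b_1,b_2$ are bounded. By (3), for $q\le\ell<\infty$,
$$\|K(V_ih)\|_\ell\le C_\ell\|V_i\|_{q/(q-2)}\|h\|_\ell.$$
Fix $\ell$ and take $N$ large. The linear part of the system is then a contraction on both $L^q\times L^q$ and $L^\ell\times L^\ell$, so the Neumann series shows that $u,v\in L^\ell$. This holds for every finite $\ell$. Since the kernel lies in $L^{r}$ for some $r>1$, both $u$ and $v$ are bounded.

In both cases, Lemma 4 and (10) now give smoothness by induction. ∎

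## 4. Proof of Theorem 1

Let $(f,g)$ be an extremal pair satisfying (10). Write
$$f=e^{(Q-\alpha)\psi},\qquad g=e^{(Q-\alpha)\tilde\psi},\qquad\text{so that}\qquad Kg=e^{\alpha\psi},\qquad Kf=e^{\alpha\tilde\psi}.$$
The measures $e^{Q\psi}\sigma$ and $e^{Q\tilde\psi}\sigma$ both have mass $I_\lambda(f,g)$. Let $\mu$ and $\tilde\mu$ be their normalizations to probability measures. Put
$$s=|\nabla\psi|^2,\qquad B=s\,x+\nabla\psi .$$
A tilde always denotes the corresponding object with $f$ and $g$ exchanged.

### Step 1. Normalization

We claim that, after replacing $(f,g)$ by $(f^\gamma,g^\gamma)$ for some $\gamma\in G$,
$$\int B\,d\mu=0. \tag{12}$$

This replacement preserves (10). It changes $\psi$ to $\psi^\gamma=(\psi-\log\omega_a)\circ\gamma$, where $\omega_a=\omega_{\gamma^{-1}}$. Write $\delta_a=\delta(\cdot,a)$. By (S3),
$$\int|\nabla\psi^\gamma|^2e^{Q\psi^\gamma}d\sigma=\frac1{1-|a|^2}\int|\delta_a\nabla\psi+\nabla\delta_a|^2e^{Q\psi}\,d\sigma. \tag{13}$$

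When $|a|=1$, the integral on the right is positive. Indeed, $\nabla\psi$ is bounded, whereas (4) shows that $\nabla\log\delta_a$ is unbounded along a horizontal great circle through $a$. By Fatou's lemma, (13) tends to $+\infty$ as $|a|\to1$.

So the left side of (13) attains its minimum over $G$. After applying a minimizing $\gamma$, the minimum is at $a=0$. By (2), the gradient of the right side at $a=0$ is $-2\int Be^{Q\psi}d\sigma$. This proves (12).

### Step 2. The spectral gap

Define $T\varphi=K(f\varphi)/Kf$. Then $T1=1$, and (10) gives $\int T\varphi\,d\tilde\mu=\int\varphi\,d\mu$. For smooth $\varphi$ with $\int\varphi\,d\mu=0$, Taylor expansion gives
$$\log\frac{R\big(f(1+t\varphi)\big)}{R(f)}=\frac{t^2}{2\kappa}\Big(\int(T\varphi)^2d\tilde\mu-\kappa^2\int\varphi^2d\mu\Big)+O(t^3).$$
If $\kappa>0$, then $f$ maximizes $R$. If $\kappa<0$, then $f$ minimizes $R$. In either case,
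$$\operatorname{Var}_{\tilde\mu}(T\varphi)\le\kappa^2\operatorname{Var}_\mu(\varphi). \tag{14}$$
The same holds with $f$ and $g$ exchanged.

### Step 3. Pointwise consequences of the equation

Fix $x$, and let $\mathbb E$ denote expectation in $y$ for the probability measure
$$e^{-\alpha\psi(x)}e^{\alpha\chi(x,y)}g(y)\,d\sigma(y).$$
Differentiate the identity $e^{\alpha\psi}=\int e^{\alpha\chi}g\,d\sigma$, as Lemma 4 allows. For unit $e\in H_x$, this gives
$$\nabla\psi=\mathbb E\,\nabla\chi,\qquad \operatorname{Hess}\psi(e,e)=\mathbb E\operatorname{Hess}\chi(e,e)+\alpha c_e,$$
where $c_e=\mathbb E\langle\nabla\chi-\nabla\psi,e\rangle^2$.

Put $c=c(x)=\mathbb E|\nabla\chi-\nabla\psi|^2$. Then $0\le c_e\le c$ and $\mathbb E|\nabla\chi|^2=s+c$. Taking the horizontal trace and using (6), we get
$$\Delta\psi=\frac m2-\Big(\frac Q2-1\Big)s-\tau c. \tag{15}$$

Where $s>0$, take $e=\nabla\psi/|\nabla\psi|$. Then (7) gives
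$$\operatorname{Hess}\psi(e,e)\ge\frac12-\frac32(s+c)+2(s+c_e)+\alpha c_e\ge\frac{1+s}2-Mc .$$
Thus, everywhere on $S$,
$$2\operatorname{Hess}\psi(\nabla\psi,\nabla\psi)\ge s\,(1+s-2Mc). \tag{16}$$

### Step 4. The test functions

By (15), for every $w\ne0$,
$$\frac{D_we^{w\psi}}{w\,e^{w\psi}}=\Big(w-\frac Q2+1\Big)B-\tau c\,x .$$
Call this smooth vector-valued function $F$ when $w=Q-\alpha$, and $U$ when $w=\alpha$. Explicitly,
$$F=(\tau+2)B-\tau c\,x,\qquad U=-\tau B-\tau c\,x .$$
The intertwining relation (9), applied to $f$ and to $g$, says that
$$TF=\kappa\tilde U,\qquad \tilde T\tilde F=\kappa U. \tag{17}$$

We claim that $F,U$ have $\mu$-mean zero and $\tilde F,\tilde U$ have $\tilde\mu$-mean zero. By (8),
$$\int F\,d\mu=\kappa\int U\,d\mu,\qquad \int\tilde F\,d\tilde\mu=\kappa\int\tilde U\,d\tilde\mu. \tag{18}$$
The difference $F-U=2(\tau+1)B$ has mean zero by (12). Since $\kappa\ne1$, the first identity in (18) shows that $F$ and $U$ both have mean zero. Because $T$ preserves means, (17) shows that $\tilde U$ has mean zero. The second identity in (18) gives the same for $\tilde F$.

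We now apply (14) to each component of $F$ and of $\tilde F$, and use (17). This yields
$$\int|\tilde U|^2d\tilde\mu\le\int|F|^2d\mu,\qquad \int|U|^2d\mu\le\int|\tilde F|^2d\tilde\mu .$$
Since $|B|^2=s^2+s$ and $\langle B,x\rangle=s$,
$$|F|^2-|U|^2=\langle F-U,F+U\rangle=4(\tau+1)\,s\,(1+s-\tau c).$$
Adding the two inequalities therefore gives
$$\mathcal E+\tilde{\mathcal E}\ge0,\qquad\text{where }\ \mathcal E=\int s\,(1+s-\tau c)\,d\mu. \tag{19}$$

### Step 5. The opposite inequality

By (S1), (15) and (16),
$$\begin{aligned}
e^{-Q\psi}\operatorname{div}\big(e^{Q\psi}s\,\nabla\psi\big)&=Qs^2+s\,\Delta\psi+2\operatorname{Hess}\psi(\nabla\psi,\nabla\psi)\\
&\ge s\Big[\frac m2+1+\Big(\frac Q2+2\Big)s-(\tau+2M)c\Big].
\end{aligned}$$
By (1), $\tau+2M\le(\frac m2+1)\tau$. Also $c\ge0$ and $\frac Q2+2=\frac m2+1+d$. Hence
$$e^{-Q\psi}\operatorname{div}\big(e^{Q\psi}s\,\nabla\psi\big)\ge\Big(\frac m2+1\Big)s\,(1+s-\tau c)+d\,s^2 .$$
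The left side has $\mu$-integral zero. Therefore
$$\mathcal E\le-\frac{2d}{m+2}\int s^2\,d\mu. \tag{20}$$
This step did not use the normalization (12), so the same bound holds for $\tilde{\mathcal E}$.

### Conclusion

Comparing (19) with (20) gives $s\equiv\tilde s\equiv0$. Since $H$ is bracket generating, $\psi$ and $\tilde\psi$ are constant.

Thus every extremal pair is the image of a pair of constants under a single $\gamma\in G$. Extremal pairs exist by Proposition 5, so $\Lambda=K1=Z_\lambda$. By (S3), the images of pairs of positive constants are exactly the pairs described in Theorem 1. All of them are extremal, by invariance. ∎

**Proof of Corollary 2.** For bounded densities and small $\alpha>0$, Theorem 1(a) gives
$$\iint\delta^{-\alpha}\rho_1(x)^{1-\alpha/Q}\rho_2(y)^{1-\alpha/Q}\le\iint\delta^{-\alpha}.$$
Both sides equal $1$ at $\alpha=0$. Comparing right derivatives there gives the stated inequality. If $\rho_1=\rho_2=\omega_a^Q$, the two sides agree for all small $\alpha$, so their derivatives agree.

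For general densities, truncate and renormalize. Then pass to the limit by monotone convergence, using $\log(2/\delta)\ge0$. ∎
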